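\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\rank}{rank}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[Derived length and class sizes]
{Bounding the derived length of a solvable group\\ by its number of class sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group whose conjugacy classes have exactly $r$ different
sizes, where $r\geq 2$. We prove that every nilpotent normal subgroup of $G$ has
derived length at most $2r-2$. In particular, this bound holds for $G$ itself
when $G$ is a $p$-group. Together with a theorem of Keller, it shows that a
solvable group $G$ has derived length at most $2r+O(\log r)$. This answers the
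question whether the derived length of a finite solvable group is bounded in
terms of its number of class sizes. The bound $2r-2$ also holds for a $p$-group
acting faithfully on an abelian $p$-group with $r$ orbit sizes, and for a
nilpotent Lie algebra with $r$ centralizer dimensions, over any field. The
argument grows out of a method of Gow for spaces of bilinear forms with a given
number of ranks.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $G$ be a finite group. For $v\in G$, we write $v^G$ for the
conjugacy class of $v$ and $C_G(v)$ for its centralizer. Our conventions for
commutators are $[x,y]=x^{-1}y^{-1}xy$ and $[x,y,z]=[[x,y],z]$. The derived
series of $G$ is $G=G^{(0)}\geq G'=G^{(1)}\geq G^{(2)}\geq\cdots$, and the
derived length $\dl(G)$ of a solvable group is the least $d$ with $G^{(d)}=1$.
The Fitting subgroup of $G$ is denoted by $F(G)$.

\begin{definition}
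We set $\cs(G)=\{|v^G|: v\in G\}$. For a normal subgroup $V$ of $G$, we set
\[
\cs_G(V)=\{|v^G|: v\in V,\ v\neq 1\}.
\]
\end{definition}

Thus $\cs_G(V)\subseteq\cs(G)$, and $|\cs(G)|=1$ precisely when $G$ is abelian.

The subject of this paper is the following question: is the derived length of a
finite solvable group $G$ bounded by a function of $|\cs(G)|$? We show that it
is, and that a linear function will do. There are three main statements.

First, let $N$ be a nilpotent normal subgroup of an arbitrary finite group $G$,
and suppose that $|\cs_G(N)|\leq r$, where $r\geq 2$. Then
\[
\dl(N)\leq 2r-2.
\]
In particular, $\dl(P)\leq 2|\cs(P)|-2$ for every non-abelian finite $p$-group
$P$. No restriction is placed on the prime. See Theorem \ref{nilpotent_bound}
and Corollary \ref{p_group_bound}.

Second, there is an absolute constant $c$ such that every non-abelian finite
solvable group $G$ satisfies
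\[
\dl(G)\leq 2|\cs(G)|+c\log|\cs(G)|.
\]
See Theorem \ref{solvable_bound}.

Third, the bound $2r-2$ holds in two linear settings. It applies to a $p$-group
that acts faithfully on an abelian $p$-group with $r$ orbit sizes (Theorem
\ref{orbit_bound}), and to a finite-dimensional nilpotent Lie algebra whose
centralizers have $r\geq 2$ different dimensions (Theorem \ref{lie_bound}).

The question is motivated by character theory. Taketa's argument \cite{T} shows
that the derived length of a $p$-group is at most its number of irreducible
character degrees, and Isaacs \cite{I1} and Gluck \cite{Gl} obtained linear
bounds for all solvable groups. The corresponding problem for class sizes is
discussed by Keller \cite{K} and in the survey \cite{CC}.

Earlier work on it is of two kinds. It\^o \cite{It} showed that a group with two
class sizes is nilpotent, and Ishikawa \cite{Ish} showed that its nilpotency
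class is at most $3$. Barnea and Isaacs \cite{BI} studied the analogous problem
for Lie algebras, while Mann \cite{M} and Isaacs \cite{I2} extended Ishikawa's
theorem to the subgroup generated by the smallest non-central classes. In the
other direction, Keller \cite{K} bounded $\dl(G/F(G))$ logarithmically in
$|\cs(G)|$ for solvable $G$. This left the Fitting subgroup, and so in
particular the case of $p$-groups. As far as we know, no bound was available
even for $p$-groups with three class sizes. Our bound in that case is $4$.

The starting point of the proof is Gow's paper \cite{Go}, which bounds the
dimension of a space of bilinear forms in terms of the number of ranks that
occur in it. Gow's basic tool, which goes back to Flanders \cite{F}, says that
all forms in the space vanish on the radicals of a form of largest rank. He uses
it to exhibit a subspace from which the largest rank is missing, and then
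inducts on the number of ranks.

We apply this tool to the commutator map of a Lie algebra. It then singles out
an ascending series of ideals along which the largest rank must rise at every
step, while each step accounts for only two terms of the derived series. The
same series makes sense in a group. Gow's theorem itself needs linearity and a
large field, and for groups we replace it by a counting argument of Isaacs
\cite{I2}, in a slightly more general form. The series, and the comparison of
its successive layers in Theorem \ref{descent}, are the new ingredients.

We do not determine the true order of growth. Unitriangular groups show that it
is at least logarithmic, and our results show that it is at most linear.

\section{Basic results for comparing centralizers}

\noindent We begin with the linear statement on which the rest is modelled. It
is Theorem 1 of \cite{Go}.

\begin{theorem}[Gow]\label{gow}
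Let $\mathcal{M}$ be a space of bilinear forms on a finite-dimensional vector
space over a field $\F$, and let $f\in\mathcal{M}$ have the largest rank, $m$,
that occurs in $\mathcal{M}$. If $|\F|\geq m+1$, then $g(x,y)=0$ for every
$g\in\mathcal{M}$, every $x$ in the left radical of $f$ and every $y$ in the
right radical of $f$.
\end{theorem}

For an element $v$ of a finite-dimensional Lie algebra $\g$, we put
$\rank v=\dim[v,\g]$. This is the codimension of the centralizer $C_\g(v)$, and
it plays the part of the class size.

\begin{corollary}\label{linear_comparison}
Let $\g$ be a finite-dimensional Lie algebra over a field $\F$ with
$|\F|>\dim\g$. Let $Y$, $Z$ and $I$ be subspaces with $[Z,\g]\subseteq Y$ and
$Z\subseteq I$, and let $K=C_\g(Z)$. If $[I,K]\not\subseteq Y$, then $I$
contains an element whose rank exceeds that of every element of $Z$.
\end{corollary}

\begin{proof}
Fix a non-degenerate bilinear form $(\ ,\ )$ on $\g$ and, for $v\in I$, define
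$f_v(x,y)=([v,x],y)$. These forms constitute a vector space. The form $f_v$ has
the same rank as $v$, its left radical is $C_\g(v)$, and its right radical is
the orthogonal space of $[v,\g]$. Hence, if $a$ has the largest rank in $I$,
Theorem \ref{gow} gives
\[
[I,C_\g(a)]\subseteq[a,\g].
\]
If $a$ were in $Z$, we would have $K\subseteq C_\g(a)$ and $[a,\g]\subseteq Y$,
and so $[I,K]\subseteq Y$. Thus the largest rank in $I$ does not occur in $Z$.
\end{proof}

Corollary \ref{linear_comparison} tells us how to find a new rank above $Z$: we
should climb until the centralizer of $Z$ first acts non-trivially modulo $Y$.
We shall follow this prescription in a finite group. The inequality needed there
is supplied by the next lemma. For abelian $L$, the lemma and its proof are due
to Isaacs \cite{I2}. The subgroups $L$ that we meet need not be abelian.

\begin{lemma}\label{counting}
Let $L$ be a normal subgroup of a finite group $G$ and let $v\in G$. Suppose
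that $L$ centralizes the set
\[
B=\{[v,e]: e\in L\}.
\]
Then $|u^G|<|v^G|$ for every $u\in B$ with $u\neq 1$.
\end{lemma}

\begin{proof}
As $L$ is normal, $B$ is contained in $L$, so the elements of $B$ commute with
each other. For $a$ and $b$ in $L$, we have
\[
[v,ab]=[v,b][v,a]^b=[v,a][v,b].
\]
The evaluation map $e\mapsto[v,e]$ is therefore a homomorphism from $L$ onto
$B$, with kernel $C_L(v)$. Put $C=C_G(v)$ and $H=LC$. Then
\[
|H:C|=|L:C_L(v)|=|B|.
\]

The subgroup $L$ centralizes $B$, and $C$ normalizes $B$ because
$[v,e]^c=[v,e^c]$ for $c\in C$. It follows that the $H$-class of $u$ lies in
$B\setminus\{1\}$. Thus $|H:C_H(u)|<|B|=|H:C|$, and we obtain
\[
|C_G(u)|\geq|C_H(u)|>|C|.
\]
This is the required inequality.
\end{proof}

We shall also use the three subgroups lemma: if $A$, $B$, $C$ are subgroups of a
group and two of $[A,B,C]$, $[B,C,A]$, $[C,A,B]$ lie in a given normal subgroup,
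then so does the third. The following standard consequence is recorded for
reference.

\begin{lemma}\label{stabilizer}
Let $A$, $W$ and $X$ be subgroups of a group. If $[W,A]\leq X$ and $[X,A]=1$,
then $A'$ centralizes $W$.
\end{lemma}

\begin{proof}
Both $[W,A,A]$ and $[A,W,A]$ are trivial. Hence so is $[A,A,W]$.
\end{proof}

\section{An ascending series of normal subgroups}

\noindent Throughout this section, $G$ is a finite group, and $V$ and $N$ are
normal subgroups of $G$ such that $V\leq N$ and $N$ is nilpotent. The case
$V=N=G$ is already the essential one.

\begin{definition}\label{series}
Put $Y_0=1$. Given a normal subgroup $Y_i$ of $G$ contained in $V$, we define
\begin{align*}
Z_i&=\{v\in V: [v,x]\in Y_i \mbox{ for all } x\in N\},\\
K_i&=C_N(Z_i),\\
Y_{i+1}&=\{v\in V: [v,x]\in Y_i \mbox{ for all } x\in K_i\}.
\end{align*}
\end{definition}

Thus $Z_i/Y_i$ and $Y_{i+1}/Y_i$ are the centralizers in $V/Y_i$ of $N$ and of
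$K_i$, respectively. By induction, $Z_i$, $K_i$ and $Y_{i+1}$ are normal
subgroups of $G$. Since $K_i\leq N$, we have
\[
1=Y_0\leq Z_0\leq Y_1\leq Z_1\leq Y_2\leq\cdots\leq V.
\]
At the bottom of the series, $Z_0=C_V(N)$, $K_0=N$ and $Y_1=Z_0$.

If $Y_i\neq V$, then $V/Y_i$ is a non-trivial normal subgroup of the nilpotent
group $N/Y_i$, and so it meets the centre non-trivially. In other words,
\begin{equation}\label{growth}
Y_i\neq V \quad\mbox{implies that}\quad Z_i\neq Y_i.
\end{equation}

The series has two properties that pull in opposite directions. The first is
that it climbs slowly when measured against the derived series of $N$.

\begin{lemma}\label{derived}
For every $i\geq 1$, the subgroup $N^{(2i-2)}$ centralizes $Y_i$, and
$N^{(2i-1)}\leq K_i$.
\end{lemma}

\begin{proof}
We know that $N$ centralizes $Y_1$. Suppose that $A=N^{(2i-2)}$ centralizes
$Y_i$. Since $[Z_i,A]\leq Y_i$, Lemma \ref{stabilizer} shows that $A'$
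centralizes $Z_i$. This says that $N^{(2i-1)}=A'\leq K_i$.

The definition of $Y_{i+1}$ now gives $[Y_{i+1},A']\leq Y_i$, and $A'$
centralizes $Y_i$. A second use of Lemma \ref{stabilizer} shows that
$A''=N^{(2i)}$ centralizes $Y_{i+1}$. The lemma follows by induction.
\end{proof}

The second property is that every step of the series produces a larger class
size. This is the counterpart for groups of Corollary \ref{linear_comparison}.

\begin{theorem}\label{descent}
Let $i\geq 0$ and let $v\in Z_{i+1}\setminus Y_{i+1}$. Then there is an element
$u\in Z_i\setminus Y_i$ such that $|u^G|<|v^G|$.
\end{theorem}

\begin{proof}
Define $L_0=K_i$ and $L_{j+1}=[L_j,N]$ for $j\geq 0$. These are normal subgroups
of $G$ contained in $K_i$, and they are eventually trivial because $N$ is
nilpotent. As $v\notin Y_{i+1}$, the subgroup $L_0$ does not centralize $v$
modulo $Y_i$. Let $L$ be the last of the $L_j$ that does not centralize $v$
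modulo $Y_i$, and put $W=\langle v\rangle Y_{i+1}$.

We claim that $[L,W]\leq Z_i$. Since $W\leq Z_{i+1}$, we have
$[W,N]\leq Y_{i+1}$, and hence
\[
[W,N,L]\leq[Y_{i+1},K_i]\leq Y_i.
\]
The subgroup $[N,L]$ centralizes $v$ modulo $Y_i$, by the choice of $L$. It also
centralizes $Y_{i+1}$ modulo $Y_i$, since it lies in $K_i$. Therefore
\[
[N,L,W]\leq Y_i.
\]
The three subgroups lemma yields $[L,W,N]\leq Y_i$. As $[L,W]$ is contained in
the normal subgroup $V$, the claim follows from the definition of $Z_i$.

Thus every commutator $[v,e]$ with $e\in L$ lies in $Z_i$. Since
$L\leq K_i=C_N(Z_i)$, all these commutators are centralized by $L$, and Lemma
\ref{counting} applies. By the choice of $L$, there is some $e\in L$ for which
$u=[v,e]$ is not in $Y_i$. Then $u\in Z_i\setminus Y_i$, so $u\neq 1$, and Lemma
\ref{counting} gives $|u^G|<|v^G|$.
\end{proof}

\begin{corollary}\label{termination}
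If $|\cs_G(V)|\leq r$, then $Y_r=V$.
\end{corollary}

\begin{proof}
Suppose that $Y_r\neq V$. By \eqref{growth}, we may choose
$v_r\in Z_r\setminus Y_r$. Repeated use of Theorem \ref{descent} produces
elements $v_i\in Z_i\setminus Y_i$, for $i=r-1,\ldots,0$, such that
\[
|v_0^G|<|v_1^G|<\cdots<|v_r^G|.
\]
These are non-identity elements of $V$ with $r+1$ different class sizes,
contrary to hypothesis.
\end{proof}

\section{Length bounds for nilpotent groups}

\noindent We now combine the two properties of the series. The first result
needs information only about the classes that lie in $V$.

\begin{theorem}\label{centralizing_bound}
Let $V$ and $N$ be normal subgroups of a finite group $G$, with $V\leq N$ and
$N$ nilpotent. If $|\cs_G(V)|\leq r$, where $r\geq 1$, then $N^{(2r-2)}$
centralizes $V$.
\end{theorem}

\begin{proof}
We have $V=Y_r$ by Corollary \ref{termination}, and $N^{(2r-2)}$ centralizes
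$Y_r$ by Lemma \ref{derived}.
\end{proof}

Taking $V=N$ gives $\dl(N)\leq 2r-1$. A closer look at the top of the series
saves one more step.

\begin{theorem}\label{nilpotent_bound}
Let $N$ be a nilpotent normal subgroup of a finite group $G$. If
$|\cs_G(N)|\leq r$, where $r\geq 2$, then
\[
\dl(N)\leq 2r-2.
\]
When $r=2$, the nilpotency class of $N$ is at most $3$.
\end{theorem}

\begin{proof}
We form the series of Definition \ref{series} with $V=N$. Corollary
\ref{termination} shows that $Y_r=N$, which means that
\[
[N,K_{r-1}]\leq Y_{r-1}.
\]
Put $A=N^{(2r-4)}$. By Lemma \ref{derived}, $A$ centralizes $Y_{r-1}$ and
$A'\leq K_{r-1}$. In particular, $[A',A]\leq Y_{r-1}$. Lemma \ref{stabilizer},
applied with $W=A'$ and $X=Y_{r-1}$, shows that $A'$ is abelian. Hence
$N^{(2r-2)}=A''=1$.

When $r=2$, we have $N'\leq K_1$ and $Y_1=Z(N)$. The displayed inclusion then
gives $[N,N']\leq Z(N)$, so that $N$ has class at most $3$.
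\end{proof}

\begin{corollary}\label{p_group_bound}
Every non-abelian finite group $G$ satisfies $\dl(F(G))\leq 2|\cs(G)|-2$. In
particular, if $P$ is a non-abelian finite $p$-group, then
\[
\dl(P)\leq 2|\cs(P)|-2.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{nilpotent_bound} with $N=F(G)$ and $r=|\cs(G)|$.
\end{proof}

The last assertion of Theorem \ref{nilpotent_bound} recovers Ishikawa's theorem
\cite{Ish}. As the first example below shows, the nilpotency class cannot be
bounded once three class sizes are allowed, so the derived length is the natural
invariant to consider.

Theorem \ref{centralizing_bound} also applies to actions in the defining
characteristic, where the module need not be completely reducible.

\begin{theorem}\label{orbit_bound}
Let a finite $p$-group $P$ act faithfully by automorphisms on a finite abelian
$p$-group $V$. If the orbits of $P$ on $V$ have $r$ different sizes, then
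$\dl(P)\leq 2r-2$.
\end{theorem}

\begin{proof}
Let $G=N$ be the semidirect product of $V$ by $P$, which is a $p$-group. Since
$V$ is abelian, the $G$-classes contained in $V$ are the $P$-orbits, and so
$|\cs_G(V)|\leq r$. By Theorem \ref{centralizing_bound}, $P^{(2r-2)}$ acts
trivially on $V$. The action is faithful, so this subgroup is trivial.
\end{proof}

\bigskip
\noindent{\bf Example 1.}
A non-abelian group of order $p^3$ has class sizes $1$ and $p$ and derived
length $2$. Corollary \ref{p_group_bound} is therefore exact for two class
sizes. The dihedral group of order $2^n$, where $n\geq 4$, has the three class
sizes $1$, $2$ and $2^{n-2}$, and its nilpotency class is $n-1$.

\bigskip
\noindent{\bf Example 2.}
Let $P$ be the group of upper unitriangular $n\times n$ matrices over $\F_p$,
where $n\geq 3$. Its derived length is $\lceil\log_2 n\rceil$. Its order is
$p^{n(n-1)/2}$, so it has at most $n^2$ class sizes. Thus
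\[
\dl(P)\geq\tfrac12\log_2|\cs(P)|,
\]
and $\dl(P)$ tends to infinity with $n$. No bound valid for all $p$-groups can
therefore be of smaller order than the logarithm of the number of class sizes.

\section{Length bounds for solvable groups}

\noindent The part of a solvable group above its Fitting subgroup is controlled
by the following theorem of Keller \cite{K}.

\begin{theorem}[Keller]\label{keller}
There are absolute constants $c_1$ and $c_2$ such that
\[
\dl(G/F(G))\leq c_1\log|\cs(G)|+c_2
\]
for every finite solvable group $G$.
\end{theorem}

It is important here that Theorem \ref{nilpotent_bound} is expressed in terms of
class sizes in $G$. We need no information about the class sizes of $F(G)$ as a
group in its own right.

\begin{theorem}\label{solvable_bound}
There is an absolute constant $c$ such that every non-abelian finite solvable
group $G$ satisfies
\[
\dl(G)\leq 2|\cs(G)|+c\log|\cs(G)|.
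\]
\end{theorem}

\begin{proof}
Put $r=|\cs(G)|$, so that $r\geq 2$. Corollary \ref{p_group_bound} and Theorem
\ref{keller} give
\[
\dl(G)\leq\dl(F(G))+\dl(G/F(G))\leq 2r-2+c_1\log r+c_2.
\]
Since $\log r\geq\log 2>0$, the constant term can be absorbed into a multiple of
$\log r$.
\end{proof}

\section{Length bounds for nilpotent Lie algebras}

\noindent We return finally to the setting of Corollary
\ref{linear_comparison}. Over a large field, that corollary alone shows that the
series terminates in time. Over a small field, we use the argument of Theorem
\ref{descent} with dimensions in place of orders.

\begin{theorem}\label{lie_bound}
Let $\g$ be a finite-dimensional nilpotent Lie algebra over any field $\F$. If
the centralizers of its elements have $r\geq 2$ different dimensions, then $\g$
has derived length at most $2r-2$.
\end{theorem}

\begin{proof}
Define ideals of $\g$ by $Y_0=0$ and
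\[
Z_i=\{v: [v,\g]\subseteq Y_i\},\qquad K_i=C_\g(Z_i),\qquad
Y_{i+1}=\{v: [v,K_i]\subseteq Y_i\}.
\]
The Jacobi identity shows that Lemma \ref{stabilizer} holds for Lie algebras.
The proofs of Lemma \ref{derived} and Theorem \ref{nilpotent_bound} then apply
without change, provided that $Y_r=\g$. Suppose instead that $Y_r\neq\g$. By
nilpotency, $Z_i\neq Y_i$ for $0\leq i\leq r$.

Assume first that $|\F|>\dim\g$. For $0\leq i<r$, the fact that
$Z_{i+1}\neq Y_{i+1}$ means that $[Z_{i+1},K_i]\not\subseteq Y_i$. By Corollary
\ref{linear_comparison}, the largest rank in $Z_{i+1}$ exceeds the largest rank
in $Z_i$. The ideals $Z_0,\ldots,Z_r$ thus provide $r+1$ different ranks, which
is a contradiction.

Now let $\F$ be arbitrary, and take $v\in Z_{i+1}\setminus Y_{i+1}$. Let $L$ be
the last term of the sequence $K_i$, $[K_i,\g]$, $[[K_i,\g],\g]$, \dots\ for
which $B=[v,L]$ is not contained in $Y_i$. For $e\in L$ and $x\in\g$, we have
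\[
[[v,e],x]=[[v,x],e]+[v,[e,x]].
\]
The first term on the right lies in $[Y_{i+1},K_i]\subseteq Y_i$, and the second
lies in $Y_i$ by the choice of $L$. Hence $B\subseteq Z_i$, and so $[B,L]=0$.

Put $H=L+C_\g(v)$, so that $\dim H=\dim C_\g(v)+\dim B$. The identity above,
with $x\in C_\g(v)$, shows that $[B,C_\g(v)]\subseteq B$. Thus
$[B,H]\subseteq B$, and this inclusion is proper because $\g$ is nilpotent and
$B\neq 0$. For $u\in B\setminus Y_i$, it follows that
\[
\dim C_\g(u)\geq\dim H-\dim[u,H]>\dim H-\dim B=\dim C_\g(v).
\]
We have found an element $u\in Z_i\setminus Y_i$ with $\rank u<\rank v$.
Descending in this way from an element of $Z_r\setminus Y_r$, we again obtain
$r+1$ different ranks. This contradiction shows that $Y_r=\g$.
\end{proof}

The gap between Example 2 and Corollary \ref{p_group_bound} remains open. We do
not know whether the derived length of a $p$-group is bounded by a multiple of
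the logarithm of its number of class sizes. If such a bound holds in the
relative form of Theorem \ref{nilpotent_bound}, then Theorem \ref{keller}
extends it to all solvable groups.

\end{document}
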